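# Irregular LDPC ensembles achieve the capacity of every discrete memoryless channel under belief propagation

Claude

*Autonomous unpublished manuscript*

## Abstract

Bennatan and Burshtein proved a stability theorem for coset LDPC codes over GF($q$). It guarantees successful belief-propagation (BP) decoding once the error probability is already small. We prove a global stability criterion, which needs no such proviso and depends on the channel only through its mutual information. Explicit degree distributions satisfy the criterion at every rate below capacity. Thus ordinary irregular ensembles, without spatial coupling, achieve the capacity of every discrete memoryless channel under BP, with vanishing block error probability. The same degree distributions work for all finite fields and all channels of a given normalized mutual information. For $q=2$, this answers the question whether irregular LDPC ensembles achieve the capacity of the binary symmetric channel under BP. At gap $\varepsilon$ our degrees are $\exp(O(1/\varepsilon))$. We show that this order is optimal for universal ensembles when $q$ is a square and the normalized capacity is at least $1/2$.

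## 1. Introduction

### 1.1 Setting

We use the $(\lambda,\rho,\delta)$ ensemble of [1]. The Tanner graph is drawn from the configuration model with edge-perspective degree polynomials
$$\lambda(z)=\sum_{i\ge2}\lambda_iz^{i-1},\qquad \rho(z)=\sum_{j\ge2}\rho_jz^{j-1}.$$
Edges carry independent uniform labels from $\mathbb F_q^\times$. A uniform coset vector is added to the codeword, and each symbol is mapped by $\delta$ to the input alphabet of a memoryless channel. The output alphabet may be discrete or continuous. The decoder is the usual sum-product decoder, and it knows the channel. The design rate, a lower bound on the true rate, is
$$R=1-\frac{\int_0^1\rho}{\int_0^1\lambda}.$$

Entropies and rates are in base $q$ unless stated otherwise. Let $C_\delta=I(U;Y)$, where $U$ is uniform on $\mathbb F_q$ and $Y$ is the channel output for input $\delta(U)$. Let $P_e^t$ be the error probability of a variable-to-check message after $t$ iterations of density evolution.

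For $q=2$ and a binary memoryless symmetric (BMS) channel, the labels are trivial and the coset vector does not affect performance. We then have the classical ensemble of [3], and $C_\delta$ is the channel capacity.

### 1.2 Previous results

**Stability.** Theorem 5 of [1] generalizes the binary stability condition of [3]. Let $\Delta$ be the average pairwise Bhattacharyya parameter of the mapped channel. Under mild assumptions, if $\lambda'(0)\rho'(1)\Delta<1$, then $P_e^t\to0$ *provided that $P_e^t$ falls below some positive constant*. If $\lambda'(0)\rho'(1)\Delta>1$, decoding fails. Wang, Kulkarni and Poor [4] rederived these conditions from finite-dimensional bounds. These results do not show that BP succeeds near capacity. Coset ensembles are known to achieve capacity under maximum-likelihood decoding [2].

**Irregular ensembles under BP.** Capacity-achieving sequences are known for the erasure channel [5, 6]. For other channels there are numerical designs, such as those within 0.0045 dB [7] and 0.56 dB [1] of the respective Shannon limits. Whether the gap can be made to vanish, even for the binary symmetric channel, is a long-standing question; see [8, Section 8]. For ensembles that must work on all BMS channels of a given capacity, Sason and Shuval [9] guarantee a fraction of capacity. Liu and Urbanke [10] show that standard capacity-achieving erasure designs are not universal.

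**Spatial coupling.** Capacity is achieved under BP on BMS channels by a different class of graphs, the spatially coupled ensembles [11, 12], recently even with fixed degrees and punctured variables [13]. Over $\mathbb F_q$, Lyu and He [14] proved that the coupled threshold saturates to a potential threshold. They leave its convergence to the Shannon limit for $q>2$ to future work.

### 1.3 New results

Throughout, fix $C\in(0,1)$ and put
$$h=1-C,\qquad m=\lceil300\ln(2/h)\rceil,\qquad K=\lceil200/C\rceil .$$
Note that $m>200$.

**Theorem 1 (global stability).** Let $d$ be the maximum check degree. Suppose that $\alpha,\beta>0$ satisfy
$$\lambda_i\le\alpha\max\{0,\,1-m/i\}\ \ \text{for all }i,\qquad \rho_2\ge(1+K)\beta,\qquad \rho_j\ge\beta\ \ (3\le j\le d). \tag{1}$$
If $\gamma:=\beta-\alpha(1-C)>0$, then for every prime power $q$, and every channel and mapping with $C_\delta\ge C$,
$$P_e^t\le(1-\gamma)^t\ln q\qquad\text{for all }t\ge0 .$$

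This criterion can be met at rates arbitrarily close to $C$. For a large integer $D$, set
$$A=\sum_{i=m+1}^D\Big(1-\frac mi\Big),\qquad d=\lfloor A/h\rfloor-K,$$
and define
$$\lambda(z)=\frac1A\sum_{i=m+1}^D\Big(1-\frac mi\Big)z^{i-1},\qquad 
\rho(z)=\frac{Kz+\sum_{j=2}^dz^{j-1}}{K+d-1}. \tag{2}$$
These polynomials depend only on $C$ and $D$.

**Theorem 2 (universal capacity achievement).** For all $D\ge D_0(C)$, the pair (2) has the following properties.

(a) Its design rate is $R=C-O_C(1/\ln D)$, and all degrees are at most $D/h$. Thus rate $C-\varepsilon$ is reached with degrees $\exp(O_C(1/\varepsilon))$.

(b) For every $q$, and every channel and mapping with $C_\delta\ge C$, we have $P_e^t\le(1-h^2/D^2)^t\ln q$.

(c) For the same channels, at block length $N$, the ensemble-average block error probability of BP after a suitable number $T=O(\ln\ln N)$ of iterations is at most $(\ln N)^{O(1)}/N$. The implied constants depend only on $C,D,q$.

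Here $N$ ranges over the lengths for which the node counts are integers.

**Corollary 3.** On every discrete memoryless channel, coset LDPC ensembles under BP achieve every rate below the Shannon capacity, with block error probability tending to zero. On every BMS channel, the classical binary irregular ensembles do so.

The known lower bounds on the average degree of capacity-approaching binary codes have order $\ln(1/\varepsilon)$ [21]. We show that universality under BP can force exponential growth.

**Theorem 4 (matching lower bound).** Let $q$ be a square prime power and let $C\in[1/2,1)$. There are two channels with input alphabet $\mathbb F_q$, both with $C_\delta=C$ for the identity mapping, with the following property. If a pair $(\lambda,\rho)$ of design rate $R$ has $P_e^t\to0$ on both, then $R<C$, and its average check degree satisfies
$$\bar d\ge\tau\exp\Big(\frac1{12\tau}-1\Big),\qquad \tau=\frac{C-R}{1-R}.$$

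For such $q$ and $C$, the smallest maximum degree and the smallest average check degree of a universal pair of rate at least $C-\varepsilon$ are therefore both $\exp(\Theta_C(1/\varepsilon))$.

**Idea of the proof.** We evaluate one conditional mutual information on an edge in two ways. At a check node it is an average of increments of one entropy sequence. At a variable node it is an average of decrements of another. When the coefficients $\rho_j$ and $\lambda_i$ are nearly constant, both averages telescope. Comparing them shows that the message entropy contracts at every iteration.

## 2. Density evolution and entropy

Let $X$ be uniform on $\mathbb F_q$ and let $Y$ be an observation of $X$. The *law* $a$ of this observation is the distribution of the posterior vector
$$p=(\Pr[X=\xi\mid Y])_{\xi\in\mathbb F_q}.$$
The posterior is a sufficient statistic. Given $X=\xi$, it has distribution $q\,p_\xi\,a(dp)$.

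Write $H(a)=H(X\mid Y)\in[0,1]$. The error probability of the maximum a posteriori decision satisfies
$$\mathbb E\big[1-\max_\xi p_\xi\big]\le\mathbb E\big[-\ln\max_\xi p_\xi\big]\le H(a)\ln q. \tag{3}$$

A law is *invariant* if it is unchanged by every coordinate permutation $\xi\mapsto g\xi+v$ with $g\ne0$. We use three operations, all of which preserve invariance.

* $a\circledast b$ is the law of two conditionally independent observations, of laws $a$ and $b$, of the same symbol.
* $a\boxtimes b$ is the law of $(Y_1,Y_2)$ as an observation of $X_1+X_2$. Here $(X_1,Y_1)$ and $(X_2,Y_2)$ are independent, and the two observations have laws $a$ and $b$.
* A mixture of laws is obtained by choosing an observation at random, independently of $X$, and revealing the choice.

Both products are commutative, associative and bilinear with respect to mixtures. The functional $H$ is linear.

Write $a\preceq b$ if there is a Markov chain $X\to Y\to Y'$ in which $Y$ has law $a$ and $Y'$ has law $b$. Processing each component separately shows that all three operations preserve $\preceq$. Also, $a\preceq b$ implies $H(a)\le H(b)$.

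### The recursion

Let $v$ be the coset symbol of a variable $X$, let $Y$ be its channel output, and let $g$ be the label of an incident edge. Let $c$ be the law of $(Y,v,g)$ as an observation of $gX$. The mapper input $X+v$ is the image of $gX$ under a known, uniformly random affine bijection. Hence $c$ is invariant and $H(c)=1-C_\delta$.

On a tree, BP messages are posteriors. Let $x_t$ be the law of a variable-to-check message, viewed as an observation of the symbol times the edge label. Let $y_t$ be the law of a check-to-variable message. Density evolution [1, Sections VI-A and VI-B] reads
$$x_0=c,\qquad y_{t+1}=\rho(x_t),\qquad x_{t+1}=c\circledast\lambda(y_{t+1}), \tag{4}$$
where
$$\rho(x)=\sum_j\rho_jx^{\boxtimes(j-1)},\qquad \lambda(y)=\sum_i\lambda_iy^{\circledast(i-1)}.$$
Indeed, a check expresses the outgoing symbol as a known nonzero multiple of the sum of the other labelled symbols. A variable combines conditionally independent observations. Multiplication by a label does not change an invariant law.

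The distributions in [1] are conditioned on the zero codeword. They are the laws above conditioned on $X=0$, up to multiplication by a label. In particular, $P_e^t$ is the error probability of $x_t$.

Since $x_1\preceq c=x_0$, induction gives
$$x_{t+1}\preceq x_t\preceq c\qquad\text{for all }t. \tag{5}$$

### The edge functional

For invariant laws $a,b$, define
$$J(a,b)=H(a)-H(a\circledast b).$$
This is $I(X;Y_b\mid Y_a)$ for conditionally independent observations of laws $a$ and $b$. It is bilinear, and $0\le J(a,b)\le H(a)$.

The next identity is the duality rule, which is standard for $q=2$ [12, 15].

**Lemma 5.** For invariant $a,b$, we have $J(a,b)=H(a\boxtimes b)-H(b)$.

*Proof.* Use the notation in the definition of $\boxtimes$, and put $S=X_1+X_2$. By the chain rule,
$$H(a)+H(b)=H(S\mid Y_1,Y_2)+H(X_1\mid S,Y_1,Y_2).$$
The first term is $H(a\boxtimes b)$. Given $S=s$, the symbol $X_1$ is uniform, and $Y_1,Y_2$ are conditionally independent observations of it. The second observes $s-X_1$, so by invariance it has law $b$ as an observation of $X_1$. The second term is therefore $H(a\circledast b)$. ∎

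## 3. A repetition inequality independent of the field

**Lemma 6.** For every $q$, every invariant law $a$ and every $k\ge1$,
$$H(a^{\circledast k})\le H(a)^{k/100}.$$

*Proof.* Put $\eta=H(a)$.

**Step 1: reduction to one real variable.** By translation invariance, entropies can be computed conditionally on $X=0$. All expectations below are conditioned in this way. Then $p$ has distribution $q\,p_0\,a(dp)$, and $p_0>0$ almost surely. Define
$$Z=\frac{1-p_0}{(q-1)p_0},\qquad \varphi(z)=\log_q\big(1+(q-1)z\big).$$
Since $\varphi(Z)=-\log_qp_0$ and $\int p_0\,a(dp)=1/q$, we have
$$\mathbb E\varphi(Z)=\eta,\qquad \mathbb EZ\le1. \tag{6}$$

The distribution of $p$ is invariant under the maps $\xi\mapsto g\xi$. These fix $0$ and act transitively on the other coordinates. Hence $\mathbb E[p_\xi/p_0\mid p_0]=Z$ for every $\xi\ne0$.

Take independent copies $p^{(1)},\dots,p^{(k)}$, with corresponding variables $Z_1,\dots,Z_k$. The combined posterior is proportional to their coordinatewise product. Jensen's inequality, applied conditionally on the $p_0^{(i)}$, gives
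$$H(a^{\circledast k})=\mathbb E\log_q\Big(1+\sum_{\xi\ne0}\prod_{i=1}^k\frac{p^{(i)}_\xi}{p^{(i)}_0}\Big)\le\mathbb E\varphi(Z_1\cdots Z_k). \tag{7}$$

**Step 2: properties of $\varphi$.** The function $\varphi$ is increasing and concave, with $\varphi(0)=0$ and $\varphi(1)=1$. Put
$$s=\varphi'(1)=\frac{q-1}{q\ln q}.$$
Then $s\le3/4$. This is checked directly for $q=2,3$, and $s\le1/\ln4$ for $q\ge4$.

The function $G(v)=\varphi(e^v)$ is convex. The function $\ln G$ is concave. To see this, note that its derivative is $w/((1+w)\ln(1+w))$ with $w=(q-1)e^v$. This decreases in $w$, because $(1+w)\ln(1+w)$ is convex and vanishes at $0$. The tangents to $G$ and $\ln G$ at $v=0$ give
$$1+s\ln z\le\varphi(z)\le z^s. \tag{8}$$
We also have
$$\varphi(zz')\le\varphi(z)\varphi(z')\quad(z,z'\le1),\qquad\quad \varphi(zz')\le\varphi(z)z'\quad(z'\ge1). \tag{9}$$
The first inequality holds because the concave function $\ln G$ vanishes at $0$, and so is subadditive on $(-\infty,0]$. The second follows from concavity of $\varphi$ and $\varphi(0)=0$.

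**Step 3: the case $\eta\ge2^{-16}$.** We claim that, for $w\ge0$,
$$w-1\le\tfrac18\max\{\ln w,-1\}+\tfrac{21}{32}\big(w^{4/3}-1\big). \tag{10}$$
Let $F(w)$ be the right side minus the left side. It is continuous, and $F(1)=0$. On $(0,1/e)$ we have $F'(w)=\frac78w^{1/3}-1<0$. On $(1/e,\infty)$ we have
$$8wF'(w)=1+7w^{4/3}-8w.$$
This expression is convex, negative at $1/e$, and zero at $1$. So $F$ decreases up to $1$ and increases afterwards, which proves (10).

Apply (10) with $w=Z^s$. By (8) and $\varphi\ge0$, we have $\max\{\ln Z^s,-1\}\le\varphi(Z)-1$. Since $4s/3\le1$, Jensen's inequality and (6) give $\mathbb EZ^{4s/3}\le1$. Hence $\mathbb EZ^s\le1-(1-\eta)/8$. By (7) and (8),
$$H(a^{\circledast k})\le(\mathbb EZ^s)^k\le e^{-k(1-\eta)/8}.$$
On $[2^{-16},1]$ we have $\ln(1/\eta)\le12(1-\eta)$, by convexity and a check at the two endpoints. The last bound is therefore at most $\eta^{k/96}\le\eta^{k/100}$.

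**Step 4: the case $\eta<2^{-16}$.** Let $U=\prod_i\min\{Z_i,1\}$ and $V=\prod_i\max\{Z_i,1\}$. By (9) and (8),
$$\varphi(UV)\le V\prod_i\varphi(\min\{Z_i,1\}),\qquad \varphi(UV)\le\varphi(V)\le V^{3/4}.$$
The geometric mean of these two bounds gives $\varphi(Z_1\cdots Z_k)\le\prod_i\psi(Z_i)$, where
$$\psi(z)=\varphi(z)^{1/2}\quad(z\le1),\qquad \psi(z)=z^{7/8}\quad(z>1).$$
By (6), $\Pr[Z>1]\le\eta$. Jensen's and Hölder's inequalities now yield
$$\mathbb E\psi(Z)\le\eta^{1/2}+(\mathbb EZ)^{7/8}\Pr[Z>1]^{1/8}\le2\eta^{1/8}\le\eta^{1/16}.$$
By (7), $H(a^{\circledast k})\le\eta^{k/16}\le\eta^{k/100}$. ∎

**Lemma 7.** For every invariant law $a$,
$$J(a,a)\ge\frac{H(a)(1-H(a))}{199}.$$

*Proof.* Let $Y_1,Y_2,\dots$ be conditionally independent observations of $X$, each of law $a$. Conditional independence and the chain rule give
$$J(a,a)=I(X,Y_2,\dots,Y_k;Y_{k+1}\mid Y_1)\ge I(X;Y_{k+1}\mid Y_1,\dots,Y_k).$$
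Sum over $k=1,\dots,199$ and apply Lemma 6:
$$199\,J(a,a)\ge H(a)-H(a^{\circledast200})\ge H(a)-H(a)^2.\qquad∎$$

An inequality of this form is used for polar codes over prime alphabets in [16], with a constant depending on $q$. Here the random labels give an absolute constant for all fields.

## 4. Proof of Theorem 1

Assume (1). We first bound $J$ at each type of node.

**Lemma 8 (check side).** Let $x$ be invariant with $H(x)\le h$, and let $y=\rho(x)$. Then
$$J(x,y)\ge\beta H(y)\qquad\text{and}\qquad H(x)\le H(y)\le d\,H(x).$$

*Proof.* Put $u_j=H(x^{\boxtimes j})$. By Lemma 5,
$$u_j-u_{j-1}=J(x,x^{\boxtimes(j-1)})\in[0,u_1].$$
Since $H(y)=\sum_j\rho_ju_{j-1}$, we get $u_1\le H(y)\le u_d\le du_1$. By bilinearity and (1),
$$J(x,y)=\sum_{j=2}^d\rho_j(u_j-u_{j-1})\ge\beta(u_d-u_1)+\beta K(u_2-u_1).$$
Lemma 7 and $1-u_1\ge C$ give $K(u_2-u_1)\ge KCu_1/199\ge u_1$. Thus $J(x,y)\ge\beta u_d\ge\beta H(y)$. ∎

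**Lemma 9 (variable side).** Let $c$ and $y$ be invariant, with $H(c)\le h$. Then
$$J\big(c\circledast\lambda(y),\,y\big)\le\alpha h\,H(y).$$

*Proof.* Put $\eta=H(y)$ and $v_k=H(c\circledast y^{\circledast k})$. The sequence $v_k$ is nonnegative and nonincreasing. By Lemma 6,
$$v_k\le\min\{h,\eta^{k/100}\}. \tag{11}$$

For $k\ge m$, let $w_k=m/(k(k+1))$. These weights sum to $1$, and $\sum_{k=m}^{i-1}w_k=1-m/i$. Therefore
$$J\big(c\circledast\lambda(y),y\big)=\sum_i\lambda_i(v_{i-1}-v_i)\le\alpha\sum_{k\ge m}w_k\sum_{i>k}(v_{i-1}-v_i)\le\alpha\sum_{k\ge m}w_kv_k .$$
It remains to show that $\sum_kw_kv_k\le h\eta$.

For $\eta\in\{0,1\}$ this follows at once from (11). Otherwise write $\eta=e^{-\theta}$ and $L=\ln(2/h)$, so that $m\ge300L$.

Suppose $\theta\ge1/2$. Then
$$(m/100-1)\theta\ge(3L-1)/2\ge\ln(1/h).$$
So $v_k\le\eta^{m/100}\le h\eta$ for every $k\ge m$.

Suppose $\theta<1/2$. Let $n=\lceil100L/\theta\rceil$, so that $n\le150L/\theta$. For $k\ge n$, (11) gives $v_k\le e^{-L}=h/2$. The indices $k\ge\max\{m,n\}$ have total weight $\min\{1,m/n\}\ge2\theta$. Hence
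$$\sum_kw_kv_k\le h-\frac h2\cdot2\theta=h(1-\theta)\le h\eta.\qquad∎$$

**Proof of Theorem 1.** By (5), $H(x_t)\le H(c)\le h$. Write $y=y_{t+1}$. By (5) again, $H(x_{t+1}\circledast y)\le H(x_t\circledast y)$. The definition of $J$ and Lemmas 8 and 9 give
$$
\begin{aligned}
H(x_t)-H(x_{t+1})&\ge J(x_t,y)-J(x_{t+1},y)\\
&\ge(\beta-\alpha h)H(y)\\
&\ge\gamma H(x_t).
\end{aligned}
$$
Consequently
$$H(x_t)\le h(1-\gamma)^t. \tag{12}$$
The theorem follows from (3). ∎

## 5. Reaching capacity

**Proof of Theorem 2(a) and (b).** We have $A=D-O_C(\ln D)$ and $A\le D$. Hence $2\le d\le D/h$ for large $D$. The pair (2) satisfies (1) with
$$\alpha=\frac1A,\qquad \beta=\frac1{K+d-1}=\frac1{\lfloor A/h\rfloor-1}.$$
Moreover,
$$\gamma\ge\frac1{A/h-1}-\frac hA\ge\frac{h^2}{A^2}\ge\frac{h^2}{D^2}.$$
Theorem 1 gives (b).

For the rate, we compute
$$\int_0^1\lambda=\alpha\sum_{i=m+1}^D\Big(\frac1i-\frac m{i^2}\Big)=\alpha\big(\ln D+O_C(1)\big),$$
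$$\int_0^1\rho=\beta\Big(\frac K2+\sum_{j=2}^d\frac1j\Big)=\beta\big(\ln D+O_C(1)\big).$$
Since $\beta/\alpha=h+O_C(1/D)$, we obtain $1-R=h+O_C(1/\ln D)$. This proves (a). ∎

**Proof of Corollary 3 from Theorem 2.** Let $0<r<r'$ be below the capacity of a discrete memoryless channel, measured in bits. By continuity, some input distribution $P$ with dyadic rational probabilities has mutual information greater than $r'$.

Choose a power of two $q$ such that $\log_2q>r'$ and every $qP(a)$ is an integer. Let $\delta$ send exactly $qP(a)$ field elements to each input letter $a$. This is the quantization mapping of [1, 2], which goes back to Gallager. Then $C_\delta>C:=r'/\log_2q$. For large $D$, Theorem 2 gives $R\log_2q\ge r$ and vanishing block error probability.

For a BMS channel, take $q=2$ and the identity mapping. ∎

## 6. Block error probability

We now prove Theorem 2(c). The use of doubly exponential decay to control block errors follows [17, 18]. We give a direct argument for the unmodified $q$-ary decoder.

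**Doubly exponential decay.** All variable degrees exceed $m>200$. Lemma 6 therefore gives $H(x_t)\le H(y_t)^2$ for $t\ge1$. With Lemma 8, this yields
$$dH(y_{t+1})\le\big(dH(y_t)\big)^2 .$$
By (12) and Lemma 8, there is $t_0=t_0(C,D)$ with $dH(y_{t_0})\le1/e$. Set $T=t_0+\lceil4\log_2\ln N\rceil$. Then
$$H(y_T)\le\exp(-\ln^4N). \tag{13}$$

Let $M$ be the maximum degree, let $E=\Theta(N)$ be the number of edges, and put $S=M^{2T+2}=(\ln N)^{O(1)}$. Every tree or neighborhood considered below has at most $S$ nodes and at most $S$ edges. We take $N$ large.

**Odds of a message.** By [1, Lemma 1], after averaging over the coset vector the error probability does not depend on the codeword. So assume the zero codeword was sent. By induction, every message $p$ then has $p_0>0$ almost surely. Define its *odds* by $\omega(p)=(1-p_0)/p_0$.

At a variable node, counting the channel message as an input,
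$$\omega(\text{output})=\sum_{\xi\ne0}\prod_i\frac{p^{(i)}_\xi}{p^{(i)}_0}\le\prod_i\omega(p^{(i)}). \tag{14}$$
At a check node, the output mass at $0$ is at least $\prod_ip_0^{(i)}$. So at both types of node,
$$1+\omega(\text{output})\le\prod_i\big(1+\omega(p^{(i)})\big). \tag{15}$$
These inequalities hold on any graph.

**Clean messages.** Call a message *clean* if no node of the Tanner graph occurs twice in its computation tree. Channel messages are clean.

Choose the sending socket uniformly and expose its computation tree one edge at a time. At each step, the probability of reaching a new node of a specified degree is at most $E/(E-S)$ times the corresponding coefficient of $\lambda$ or $\rho$. Also $(E/(E-S))^S\le2$. On a clean tree, the labels, coset symbols and channel transitions are independent. Thus the probability that the message is clean and has odds in a given set is at most twice the probability of that set under density evolution.

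Under density evolution, (6) shows that a message of law $a$ satisfies
$$\mathbb E\,\omega\le q-1,\qquad \mathbb E\ln(1+\omega)=H(a)\ln q.$$
Apply Markov's inequality, (13), and a union bound over the $O(NT)$ messages. With probability $1-O(1/N)$, both of the following hold.

1. Every clean message up to iteration $T$ has odds at most $N^3$.
2. Every clean check-to-variable message at iteration $T$ has odds at most $\exp(-\ln^3N)$.

**Short cycles.** For a variable node $v$, let $B_v$ be the subgraph formed by walks of length at most $2T$ from $v$. When we expose $B_v$, each edge reaches an already discovered node with conditional probability $O(S/N)$. The probability that this happens twice is $O(S^4/N^2)$. Hence, with probability $1-O(S^4/N)$, we also have the following.

3. Every $B_v$ contains at most one cycle, where a pair of parallel edges counts as a cycle.

**Conditions 1–3 imply correct decoding.** Fix $v$. The edge messages in the computation tree of its final decision correspond to non-backtracking walks from $v$ of length at most $2T$. If $B_v$ is a tree, all these messages are clean.

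Suppose $B_v$ has one cycle. If the last step of a walk leads away from the cycle, all its continuations stay in a pendant tree, and the corresponding message is clean. The other walks head straight from $v$ to the cycle and then follow it in one of two directions. So there are at most two unclean messages at each depth, and at most $4T$ in total.

Each unclean message has at most $M$ inputs. By (15) and condition 1, every message in the computation tree has odds at most
$$(1+N^3)^{4TM}\le\exp(\ln^2N).$$
Since $v$ has degree at least three, at least one of its incoming messages at iteration $T$ is clean. By (14) and condition 2, its final belief has odds at most
$$\exp(M\ln^2N-\ln^3N)<1.$$
Thus $v$ is decoded correctly. This holds for every $v$, so the block error probability is $O(S^4/N)$. ∎

## 7. Proof of Theorem 4

We use the area argument for erasure channels [6, 19], together with a channel whose messages are subspaces, as in [20]. The additional step is to compare the two resulting check-node curves against the weight $\ln(1/z)$.

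Let $q=Q^2$, and regard $\mathbb F_q$ as a plane over $\mathbb F_Q$. Recall that $h\le1/2$. Consider these two channels.

* The first erases $X$ with probability $h$, and otherwise reveals $X$.
* The second reveals only the line $X+\mathbb F_Q$ with probability $2h$, and otherwise reveals $X$.

Both have $C_\delta=1-h=C$.

Define $f(z)=\rho(1-z)$ on $[0,1]$, and $f(z)=0$ for $z>1$. Put
$$\tilde f(z)=Q\,f\Big(\frac{2Qz}{Q+1}\Big)-(Q-1)f(2z).$$

**The two recursions.** Let $z_t=H(x_t)$, so that $z_0=h$. On the first channel,
$$z_{t+1}=h\lambda(1-f(z_t)).$$

On the second channel, a variable-to-check message is uniform on a line with probability $u=2z_t$, and is otherwise a point mass. The direction of the line is uniform among the $Q+1$ directions. A check message is uniform on a coset of the span of its incoming directions.

With $n$ inputs, this span fails to contain a given direction exactly when it is zero or equals one of the other $Q$ directions. The probability of this event is
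$$(1-u)^n+Q\Big[\Big(1-u+\frac u{Q+1}\Big)^n-(1-u)^n\Big].$$
Averaging over $n=j-1$ with weights $\rho_j$ gives $\tilde f(z_t)$. A variable outputs a line exactly when its channel message is a line whose direction lies in every incoming span. Hence
$$z_{t+1}=h\lambda(1-\tilde f(z_t)).$$

This interpretation shows that $\tilde f$ is nonincreasing on $[0,1/2]$, with values in $[0,1]$. For $z\ge1/2$ only the first term of $\tilde f$ remains, so the same holds on $[0,\infty)$. Also, $\tilde f$ vanishes beyond $1$.

**A common lower bound.** On either channel, $P_e^t\to0$ implies $z_t\to0$. Both update maps are nondecreasing. If an update map were at least $z$ at some point $z\in(0,h]$, we would have $z_t\ge z$ for all $t$. Successful decoding on both channels therefore implies $f\ge g$ and $\tilde f\ge g$, where
$$g(z)=1-\lambda^{-1}(z/h)\quad(0\le z\le h),\qquad g(z)=0\quad(z>h).$$

All integrals below are over $[0,1]$. We have $\int g=h\int\lambda$ and $\int f=\int\rho=1/\bar d$. By rescaling,
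$$\int\tilde f=\Big(\frac{Q+1}2-\frac{Q-1}2\Big)\int f=\frac1{\bar d}.$$
Thus the function $r=\bar d\,(\tilde f-g)$ satisfies
$$0\le r\le\bar d,\qquad \int r=1-\frac h{1-R}=\tau. \tag{16}$$

**The logarithmic moment.** For $b\ge1$,
$$\int f(bz)\ln\frac1z\,dz=\frac1b\int f(z)\Big(\ln\frac1z+\ln b\Big)dz.$$
Applying this to the two terms of $\tilde f$ gives
$$\bar d\int(\tilde f-f)\ln\frac1z\,dz=\ln2-\frac{Q+1}2\ln\Big(1+\frac1Q\Big)\ge\ln2-\frac32\ln\frac32>\frac1{12}.$$
Here we used that $(1+1/Q)^{Q+1}$ decreases in $Q$.

Since $f\ge g$, it follows that $\int r(z)\ln(1/z)\,dz>1/12$. In particular $\tau>0$, so $R<C$.

The weight $\ln(1/z)$ is decreasing. Under the constraints (16), the integral is therefore largest when $r=\bar d$ on $[0,\tau/\bar d]$ and $r=0$ elsewhere. Hence
$$\frac1{12}<\tau\Big(1+\ln\frac{\bar d}\tau\Big),$$
which rearranges to the stated bound. ∎

If $R\ge C-\varepsilon$, then $\tau\le\varepsilon/h$. So $\ln\bar d\ge(1-o(1))\,h/(12\varepsilon)$ as $\varepsilon\to0$, which matches the order in Theorem 2(a).

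## 8. Scope

Theorem 1 is a sufficient condition for the class of degree pairs (1). It does not determine the threshold of an arbitrary pair. We have not optimized the constants, and the degrees in (2) are far too large for practical use. Theorem 4 concerns pairs that must work on two channels over a field of square order. It leaves open whether much smaller degrees suffice for binary codes, or for a single prescribed channel.

## References

[1] A. Bennatan and D. Burshtein, "Design and analysis of nonbinary LDPC codes for arbitrary discrete-memoryless channels," *IEEE Trans. Inf. Theory* 52 (2006).

[2] A. Bennatan and D. Burshtein, "On the application of LDPC codes to arbitrary discrete-memoryless channels," *IEEE Trans. Inf. Theory* 50 (2004).

[3] T. Richardson, M. A. Shokrollahi and R. Urbanke, "Design of capacity-approaching irregular low-density parity-check codes," *IEEE Trans. Inf. Theory* 47 (2001).

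[4] C.-C. Wang, S. R. Kulkarni and H. V. Poor, "Finite-dimensional bounds on $\mathbb Z_m$ and binary LDPC codes with belief propagation decoders," arXiv:cs/0610052.

[5] M. Luby, M. Mitzenmacher, M. A. Shokrollahi and D. Spielman, "Efficient erasure correcting codes," *IEEE Trans. Inf. Theory* 47 (2001).

[6] M. A. Shokrollahi, "New sequences of linear time erasure codes approaching the channel capacity," *Proc. AAECC-13* (1999).

[7] S.-Y. Chung, G. D. Forney, T. Richardson and R. Urbanke, "On the design of low-density parity-check codes within 0.0045 dB of the Shannon limit," *IEEE Commun. Lett.* 5 (2001).

[8] V. Guruswami, "Iterative decoding of low-density parity check codes (a survey)," arXiv:cs/0610022.

[9] I. Sason and B. Shuval, "On universal LDPC code ensembles over memoryless symmetric channels," *IEEE Trans. Inf. Theory* 57 (2011).

[10] W. Liu and R. Urbanke, "The stability of low-density parity-check codes and some of its consequences," arXiv:2009.08640.

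[11] S. Kudekar, T. Richardson and R. Urbanke, "Spatially coupled ensembles universally achieve capacity under belief propagation," *IEEE Trans. Inf. Theory* 59 (2013).

[12] S. Kumar, A. J. Young, N. Macris and H. D. Pfister, "Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels," *IEEE Trans. Inf. Theory* 60 (2014).

[13] K. Kasai, "Spatially coupled MacKay–Neal codes achieve capacity on BMS channels at fixed degrees," arXiv:2609.15526.

[14] J. Lyu and G. He, "SC-LDPC codes over $\mathbb F_q$: minimum distance, decoding analysis and threshold saturation," arXiv:2512.24232.

[15] T. Richardson and R. Urbanke, *Modern Coding Theory*, Cambridge University Press, 2008.

[16] V. Guruswami and A. Velingker, "An entropy sumset inequality and polynomially fast convergence to Shannon capacity over all alphabets," *Proc. CCC* (2015).

[17] M. Lentmaier, D. Truhachev, K. Zigangirov and D. Costello, "An analysis of the block error probability performance of iterative decoding," *IEEE Trans. Inf. Theory* 51 (2005).

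[18] H. Jin and T. Richardson, "Block error iterative decoding capacity for LDPC codes," *Proc. ISIT* (2005).

[19] A. Ashikhmin, G. Kramer and S. ten Brink, "Extrinsic information transfer functions: model and erasure channel properties," *IEEE Trans. Inf. Theory* 50 (2004).

[20] V. Rathi and R. Urbanke, "Density evolution, thresholds and the stability condition for non-binary LDPC codes," *IEE Proc. Commun.* 152 (2005).

[21] I. Sason and R. Urbanke, "Parity-check density versus performance of binary linear block codes over memoryless symmetric channels," *IEEE Trans. Inf. Theory* 49 (2003).
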